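\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\p}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{\Large Affine area of the Wulff shape and rigidity of minimal foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove rigidity theorems of E.~Hopf type for two monotone variational problems on the three-torus: the equation $\Delta u=V_u(x,u)$ in two independent variables, and the minimal surface problem of a Riemannian metric.

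The main estimate says that the phase space volume occupied by KAM foliations is at most the affine area of the Wulff shape. No smallness of the potential or the curvature is required.

It follows that if every rotation vector carries a smooth minimal foliation, with closed leaves in the rational case, then $V$ is independent of $u$. Under the same hypothesis a Riemannian metric satisfies a sharp volume inequality, and a conformally flat metric is flat. Nothing is assumed about the dependence of the foliations on the rotation vector.
\end{abstract}

\section{Introduction}
This paper concerns the semilinear equation
\begin{equation}\label{pde}
\Delta u=V_u(x,u)\quad\mbox{for}\ u:\R^n\to\R\, ,
\end{equation}
where $V$ is smooth and $1$-periodic in all its variables. It is the continuum counterpart of the Frenkel-Kontorova model, and the simplest of the problems to which Moser \cite{Moser86} and Bangert \cite{Bangert87} extended Aubry-Mather theory. For every rotation vector $\omega\in\R^n$, there is an ordered family of global minimizers for which $u-\omega\cdot x$ is bounded. Their graphs either fill the torus $\T^{n+1}$ and form a {\it foliation}, or leave gaps and form a {\it lamination}.

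Deciding between these alternatives is a central problem of the theory. For recurrence relations, Mather \cite{Mather} and Mramor and Rink \cite{MR} studied it by means of the Peierls barrier, and it is proved in \cite{MR} that laminations survive perturbations of the potential. In the other direction, Moser's KAM theorem \cite{Moser88} shows that smoothly linearizable foliations with a Diophantine rotation vector survive as well.

In these results the rotation vector is fixed and the potential varies. We shall fix the potential instead. If $V_u\equiv0$, then every rotation vector carries a foliation. Are there other such potentials? For $n=1$ there are none. This is a version of E.~Hopf's theorem \cite{Hopf} that a two-torus without conjugate points is flat, see \cite{Knauf, BP}. For $n\geq2$, rigidity questions of this kind were taken up by Bialy and MacKay \cite{BM}, and the question above is listed as open in \cite{Problems} (Question 4). Bangert \cite{BangertICM} asked its analogue for minimal hypersurfaces in a Riemannian torus. The difficulty is that Hopf's proof, like that of Burago and Ivanov \cite{BI} for geodesics in higher dimensions, averages over an invariant Liouville measure. An elliptic equation has no flow that preserves such a measure.

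We answer the question for $n=2$ and smooth foliations. Let us call (\ref{pde}) {\it integrable} if every rational rotation vector carries a smooth minimal foliation with periodic leaves, and every Diophantine rotation vector carries some smooth minimal foliation. We assume no uniform bounds, no relation between the different foliations and nothing at all about Liouville vectors. By a {\it KAM foliation} we mean a minimal foliation that is smoothly conjugate to a linear one. Precise definitions are given in Section \ref{secfol}. Our first main result is:

\begin{theorem}\label{th1}
Let $n=2$ and $V\in C^\infty(\T^3)$. If equation (\ref{pde}) is integrable, then $V_u\equiv0$.

More generally, whenever $V_u\not\equiv0$, there is a set of positive Lebesgue measure of points $(x,u,p)\in\T^3\times\R^2$ that are not the $1$-jet of a leaf of any KAM foliation.
\end{theorem}

\noindent The second statement is a converse KAM theorem that applies to every nontrivial potential.

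Next, let $g$ be a Riemannian metric on $\T^3=\R^3/\Z^3$. Integrability is defined as before, using foliations by minimal surfaces. The least area in a homology class defines the stable norm on $H_2(\T^3,\R)\cong\R^3$. The unit ball $W\subset\R^3$ of the dual norm is called the {\it Wulff shape}, and we write $|W|$ for its volume. Our second main result is:

\begin{theorem}\label{th2}
For every smooth metric $g$ on $\T^3$, the set of unit vectors that are normal to a KAM foliation has Liouville measure at most $\sqrt{12\pi|W|}$. If $g$ is integrable, then
\begin{equation}\label{volume}
\vol(g)^2\leq\frac{3}{4\pi}|W|\, ,
\end{equation}
with equality if and only if $g$ is flat.
\end{theorem}

\begin{corollary}\label{conformal}
Let $g=a\,g_0$, where $g_0$ is a constant metric on $\T^3$ and $a>0$ is a smooth function. Then the normals of KAM foliations occupy at most the fraction
$$\Big(\int_{\T^3}a\,dz\Big)^{3/2}\Big/\int_{\T^3}a^{3/2}\,dz$$
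of the unit tangent bundle. If $g$ is integrable, then $a$ is constant.
\end{corollary}

\noindent Every metric on $\T^2$ is conformally flat, so the corollary is a three-dimensional form of Hopf's theorem. It answers Bangert's question for smooth foliations of conformally flat three-tori. Some restriction on the metric is necessary, see Remark \ref{example}. For geodesics and billiards, quantitative forms of Hopf rigidity were obtained by Bialy \cite{Bialy}.

The idea of the proofs is as follows. The derivative of a foliation with respect to its rotation vector solves a planar conductivity equation on each leaf. The Jacobian of this solution is nonnegative, by a theorem of Alessandrini and Nesi \cite{AN}, and two of its weighted averages are known exactly. H\"older's inequality between them bounds the Liouville measure by the affine area of $\p W$. This is done in Section \ref{secmain}, where we also prove that the derivative exists and that no Liouville measure is concentrated on a null set of rotation vectors. Section \ref{seccont} shows that the KAM foliations of an integrable problem fill almost all of phase space, and Section \ref{secrigid} completes the proofs.

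Two cases are not settled here. The planarity of the leaves is essential, so $n\geq3$ remains open. Moreover, we do not exclude a nontrivial potential that has foliations for all rotation vectors, some of which are merely Lipschitz.

\section{Minimal foliations}\label{secfol}
This section puts the two problems in a common framework and collects some standard facts. We write $z=(x,u)\in\R^2\times\R$, and $\av{h}$ denotes the integral of $h$ over $\T^3$. Smooth means $C^\infty$, and $B_R\subset\R^2$ is the disc of radius $R$ around the origin.

\subsection{Calibrations}
To every $z\in\T^3$ we attach a convex set $K_z\subset\R^3$, in one of two ways.
\begin{itemize}
\item[{\bf P.}] For a potential: $K_z:=\{X\, |\, X_3\leq V(z)-\frac12(X_1^2+X_2^2)\}$.
\item[{\bf R.}] For a Riemannian metric: $K_z:=\{X\, |\, g_z(X,X)\leq\det g_z\}$.
\end{itemize}
Let $\Sigma_z:=\p K_z$ and $F(z,\xi):=\sup_{X\in K_z}\xi\cdot X$. The {\it action} of a surface with Euclidean unit normal $\bf n$ is the integral of $F(z,{\bf n})$ over it. In case {\bf P}, the action of a graph is $\int\frac12|\nabla u|^2+V(x,u)\,dx$. In case {\bf R}, the action is the Riemannian area.

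The surfaces $\Sigma_z$ have positive curvature. Thus, if $X,X'\in\Sigma_z$ and $\xi$ is an outer normal at $X$, then
\begin{equation}\label{convex}
\xi\cdot(X-X')\geq c\,|\xi|\,|X-X'|^2\, ,
\end{equation}
where $c>0$ is uniform as long as $X$ stays bounded.

Let $f:\R^3\to\R$ be smooth and without critical points. In case {\bf P} we always require that $f_u>0$. Let $X(z)$ be the point of $\Sigma_z$ with outer normal $df(z)$. In case {\bf P},
$$X=\big(-\psi,\,V-\tfrac12|\psi|^2\big)\quad\mbox{with}\quad\psi:=-\nabla_xf/f_u\, .$$
Here $\psi$ is the slope of the level sets of $f$, and along each of these graphs $\dv X=V_u-\Delta u$. In case {\bf R}, $X$ is $\sqrt{\det g}$ times the Riemannian unit normal of the level sets. So in both cases, the level sets are extremal if and only if $\dv X=0$. One then calls $X$ their {\it calibration}. The flux of $X$ through a surface is at most its action, with equality on the level sets, and so these are global minimizers.

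\subsection{KAM foliations}
\begin{definition}
A {\it minimal foliation with normal vector} $\nu\in\R^3\setminus\{0\}$ is a foliation of $\T^3$ whose lifted leaves are extremal and are the level sets of a function $f$ as above, with $f-\nu\cdot z$ bounded. It is a {\it KAM foliation} if $f$ can be chosen so that $f-\nu\cdot z$ is $\Z^3$-periodic.
\end{definition}

\noindent For a KAM foliation we always make such a choice. Only the direction of $\nu$ matters, and in case {\bf P} only $\nu_3>0$ is allowed. If $\nu=(-\omega,1)$, then $\omega$ is the {\it rotation vector}.

We call $\nu$ {\it rational} if it is a multiple of an integer vector. A foliation with rational $\nu$ is {\it periodic} if each lifted leaf is invariant under all $k\in\Z^3$ with $\nu\cdot k=0$. We call $\nu$ {\it Diophantine} if there are $\gamma,\tau>0$ with $|\nu\times k|\geq\gamma|k|^{-\tau}$ for all $k\in\Z^3\setminus\{0\}$. For $\nu=(-\omega,1)$ this is equivalent, with another $\gamma$, to
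\begin{equation}\label{dioph}
{\rm dist}(l\omega,\Z^2)\geq\gamma\, l^{-\tau}\quad\mbox{for all integers}\ l\geq1\, .
\end{equation}
The directions that are not Diophantine form a set of Hausdorff dimension zero.

\begin{definition}
A potential or metric is {\it integrable} if every rational $\nu$ carries a periodic minimal foliation and every Diophantine $\nu$ carries a minimal foliation.
\end{definition}

\begin{remark}
Periodicity corresponds to the vanishing of the periodic Peierls barrier, as in \cite{MR}, and Theorem \ref{th1} is false without it. For $V=\frac12\sin^2(2\pi u)$, the slope fields $\psi=\sqrt{2(E+V)}\,e$ with $E>0$ and $|e|=1$ define foliations of all nonzero rotation vectors, while $\psi=\sin(2\pi u)\,e$ defines a nonperiodic one of rotation vector zero.
\end{remark}

\begin{proposition}\label{linearize}
A minimal foliation that is periodic, or has a Diophantine normal vector, is a KAM foliation.
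\end{proposition}
\begin{proof}
The integer translations permute the leaves. So $f(z+k)=h_k(f(z))$ for commuting smooth diffeomorphisms $h_k$ of $\R$, and $h_k$ has translation number $\nu\cdot k$. We need to conjugate the $h_k$ simultaneously and smoothly to translations.

In the periodic case, the $h_k$ are the powers of a single diffeomorphism without fixed points, and this is elementary. In the Diophantine case we may assume that $\nu=(-\omega,1)$. Then $h_{e_1}$ and $h_{e_2}$ descend to the circle $\R/h_{e_3}$, with rotation numbers $-\omega_1$ and $-\omega_2$. By the theorem of Fayad and Khanin \cite{FK}, commuting smooth circle diffeomorphisms whose rotation numbers satisfy (\ref{dioph}) are simultaneously smoothly conjugate to rotations.
\end{proof}

\subsection{The Wulff shape}
The Wulff shape $W$ is the closure of the set of averages $\av{Y}$ of all bounded divergence-free fields on $\T^3$ with $Y(z)\in K_z$. Let $\varphi$ be its support function and put $\beta(\omega):=\varphi(-\omega,1)$. This is a finite convex function on $\R^2$. In case {\bf R}, the set $W$ is a symmetric convex body and $\varphi$ is the stable norm, by the duality of mass and comass.

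\begin{proposition}\label{wulff}
Let $X$ and $X'$ calibrate KAM foliations with normal vectors $\nu,\nu'$ and defining functions $f,f'$. Then $\varphi(\nu)=\nu\cdot\av{X}$ and
\begin{equation}\label{compare}
\av{df\cdot(X-X')}\leq|\nu-\nu'|\,|\av{X-X'}|\, .
\end{equation}
\end{proposition}
\begin{proof}
For every divergence-free $Y$ we have $\av{df\cdot Y}=\nu\cdot\av{Y}$. If $Y(z)\in K_z$, then $df\cdot Y\leq df\cdot X$, and this gives the first claim. Applied to $X'$, it shows that $\nu'\cdot\av{X-X'}\leq0$. So the left side of (\ref{compare}) is at most $(\nu-\nu')\cdot\av{X-X'}$.
\end{proof}

\noindent By (\ref{convex}) and (\ref{compare}), each normal vector carries at most one KAM foliation. We denote its calibration by $X^\nu$, or by $X^\omega$ when $\nu=(-\omega,1)$, and we write
$$\K:=\{\,\omega\in\R^2\, |\, \omega\ \mbox{carries a KAM foliation}\,\}\, .$$
The proposition also shows that
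\begin{equation}\label{subgradient}
-\av{(X^\omega_1,X^\omega_2)}\ \mbox{is a subgradient of}\ \beta\ \mbox{at}\ \omega\in\K\, .
\end{equation}

\subsection{A Lipschitz estimate}
The following bounds are of the kind proved in \cite{Moser86}. We need to know how they depend on $\omega$.

\begin{proposition}\label{lipschitz}
There is a constant $C$, depending only on $V$ or $g$, such that every KAM foliation satisfies the following.
\begin{itemize}
\item In case {\bf P}: $|\psi-\omega|\leq C$, $\ \osc(f-u+\omega\cdot x)\leq C$ and $|d\psi|\leq C(1+|\omega|)$.
\item In case {\bf R}: $|dX|\leq C$.
\end{itemize}
\end{proposition}
\begin{proof}
In case {\bf P}, let $u^t$ be the leaf $\{f=t\}$. It is increasing in $t$, with $u^{t+1}=u^t+1$ and $u^t(x+k)=u^{t+\omega\cdot k}(x)$ for $k\in\Z^2$. So $v:=u^t-\omega\cdot x$ satisfies $|v(x+k)-v(x)|\leq1$, and hence $\osc v\leq2+\sqrt2\sup|\nabla v|$. For every $\ell>0$ one has the interior estimate
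$$\sup|\nabla v|\leq C(\ell^{-1}\osc v+\ell\sup|\Delta v|)\, .$$
For large $\ell$ this bounds $\nabla v$ and $\osc v$, which proves the first two claims. Applied to $\p_iv$, the same estimate bounds the Hessian of $u^t$ by $C(1+|\omega|)$. Finally, $\zeta:=\p_tu^t$ is a positive solution of $\Delta\zeta=V_{uu}\zeta$. So $\psi_u=\nabla\log\zeta$ is bounded, by Harnack's inequality and the interior estimate. The bound on $d\psi$ follows.

In case {\bf R}, $\zeta:=1/|df|_g$ is a positive Jacobi field on each leaf. The leaves are thus complete, two-sided and stable, and their second fundamental forms are uniformly bounded by Schoen's estimate \cite{Schoen}. As before, the tangential gradient of $\log\zeta$ is then bounded. Up to sign, it is the derivative of the unit normal in the normal direction.
\end{proof}

\section{The Liouville measure}
We now describe the Liouville measure in a way that covers both cases, and express it in coordinates adapted to a KAM foliation.

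\subsection{Definition by affine area}
The {\it affine area} of a smooth convex surface in $\R^3$ is its area measure multiplied by the fourth root of its Gauss curvature. On the graph of a function $h$ it equals $|\det D^2h|^{1/4}$ times Lebesgue measure. A linear map $A$ of $\R^3$ multiplies it by $|\det A|^{1/2}$, see \cite{Schneider}.

\begin{definition}
The {\it phase space} is $\Sigma:=\{(z,X)\, |\, z\in\T^3,\ X\in\Sigma_z\}$. The {\it Liouville measure} $m$ on $\Sigma$ is the integral over $z$ of the affine area of $\Sigma_z$.
\end{definition}

\noindent In case {\bf P} this is the Lebesgue measure $dx\,du\,dp$ on $1$-jets. In case {\bf R}, $\Sigma_z$ is the image of a Euclidean unit sphere under a linear map of determinant $\det g_z$. So $m$ is the usual measure on the unit tangent bundle, of total mass $4\pi\vol(g)$.

For $A\subset\K$ we put
$$\Gamma(A):=\{(z,X^\omega(z))\, |\, z\in\T^3,\ \omega\in A\}\, .$$
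We only use sets $A$ that are the intersection of $\K$ with a Borel set. Such sets, the sets $\Gamma(A)$ and the sets $\K_N$ below are continuous images of Borel sets in Polish spaces of smooth maps. Hence they are Lebesgue measurable.

\subsection{Straightening a foliation}\label{secstraight}
Let $\omega\in\K$ and $\nu=(-\omega,1)$. A {\it straightening} is a smooth diffeomorphism $\Phi$ of $\T^3$, isotopic to the identity, such that up to a constant
$$f(\Phi(x,y))=y-\omega\cdot x\, .$$
In case {\bf P} we take $\Phi(x,y)=(x,U(x,y))$, where the hull function $U$ is determined by this equation. In case {\bf R}, a straightening exists by the theorem of Laudenbach and Blank \cite{LB} that cohomologous nonvanishing closed $1$-forms on a closed three-manifold are isotopic.

We denote by $\K_N$ the set of $\omega\in\K$ with $|\omega|\leq N$ that have a straightening for which the first and second derivatives of $\Phi$ and $\Phi^{-1}$ are bounded by $N$. Thus $\K=\bigcup_N\K_N$.

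Under $\Phi$ we transform the elements of $K_z$ as $2$-forms, that is, by the linear map $(\det d\Phi)\,d\Phi^{-1}$. This preserves actions, fluxes, the property of being divergence-free and the averages of divergence-free fields. The determinant of this map is $(\det d\Phi)^2$, so it also preserves the Liouville measure.

In straightened coordinates, let $X(z,p)$ be the point of $\Sigma_z$ with outer normal $\nu-(p,0)$, where $p\in\R^2$. In particular $X(z,0)=X^\omega(z)$. We define
$$Y:=X(z,p)-X(z,0)\, ,\qquad J:=-(Y_1,Y_2)\, ,\qquad L(z,p):=(\nu-(p,0))\cdot Y\, .$$
The action of a graph $y=\omega\cdot x+\vartheta(x)$, minus the flux of $X^\omega$ through it, is then $\int L(z,\nabla\vartheta)\,dx$.

\begin{lemma}\label{local}
Let $\omega\in\K_N$ and let $\sigma(z):=\p_p^2L(z,0)$. With constants that depend only on $N$ and on $V$ or $g$, the following holds.
\begin{itemize}
\item[(i)] $L\leq C|p|^2$ for all $p$. For $|p|\leq1$, also $L\geq|p|^2/C$ and $|Y|\leq C|p|$.
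\item[(ii)] As $p\to0$, we have $J=\sigma p+O(|p|^2)$ and $-\nu\cdot Y=\frac12J\cdot\sigma^{-1}J+O(|J|^3)$.
\item[(iii)] $\det\sigma=U_y^4$ in case {\bf P}, and $\det\sigma=|df|_g^{-4}$ in case {\bf R}.
\end{itemize}
\end{lemma}
\begin{proof}
In case {\bf P} one computes that $L=\frac12U_y^2|p|^2$. In case {\bf R}, with $g$ written in the new coordinates and $\xi=\nu-(p,0)$,
$$L=\sqrt{\det g}\,\big(|\xi|_g-g^{-1}(\nu,\xi)/|\nu|_g\big)\, .$$
This function is convex in $p$ and grows linearly. Its Hessian $\sigma$ is $\sqrt{\det g}/|\nu|_g$ times the Gram matrix of the components of $dx_1,dx_2$ orthogonal to $\nu$. That Gram matrix has determinant $1/(|\nu|_g^2\det g)$. Statements (i) and (iii) follow. For (ii), note that $\p_pL=J$ because $X(z,p)=\p_\xi F(z,\xi)$, and that $-\nu\cdot Y=p\cdot J-L$.
\end{proof}

\noindent The linear map $Y\mapsto(J,-\nu\cdot Y)$ preserves volume. So by (ii),
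\begin{equation}\label{element}
\mbox{the affine area element of}\ \Sigma_z\ \mbox{at}\ X^\omega(z)\ \mbox{is}\ (\det\sigma)^{-1/4}\,dJ\, .
\end{equation}

\section{The main estimate}\label{secmain}
The goal of this section is Theorem \ref{main}, which bounds $m(\Gamma(A))$ in terms of $\beta$. Integrability is not assumed. We need two preliminary results.

\subsection{An inequality for planar conductivities}
Fix $\omega\in\R^2\setminus\Q^2$ and let $D:=\nabla_x+\omega\,\p_y$ be the gradient along the planes $y=\omega\cdot x+t$. On the Fourier mode $(k,l)\in\Z^2\times\Z$ it acts as $2\pi i(k+l\omega)$, which vanishes only when $(k,l)=0$.

\begin{proposition}\label{cell}
Let $\sigma$ be a smooth field of positive definite symmetric $2\times2$ matrices on $\T^3$. Let $E\in L^2(\T^3)$ be a $2\times2$ matrix field with $\av{E}=I$, whose columns satisfy $D\times E_i=0$ and $D\cdot(\sigma E_i)=0$. Put $\sigma_*:=\av{\sigma E}$. Then
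\begin{equation}\label{holder}
\av{(\det\sigma)^{3/4}\,|\det E|}\leq(\det\sigma_*)^{3/4}\, .
\end{equation}
If equality holds, then $\det\sigma$ is constant.
\end{proposition}
\begin{proof}
{\bf Step 1.} At a mode $(k,l)\neq0$, the Fourier coefficients of $E_1$ and $E_2$ are parallel to $k+l\omega$. Those of $\sigma E_1$ and $\sigma E_2$ are orthogonal to it. By Parseval's identity, therefore,
\begin{equation}\label{null}
\av{\det E}=1\, ,\qquad\av{\det\sigma\det E}=\det\sigma_*\, ,\qquad\av{E^T\sigma E}=\sigma_*\, .
\end{equation}
In particular $\sigma_*$ is positive definite. These identities are classical in the theory of composites \cite{Milton}.

{\bf Step 2.} We claim that $\det E\geq0$. For almost every $t$, the restriction of $E$ to the plane $y=\omega\cdot x+t$ is the gradient of a map $\chi=(\chi_1,\chi_2)$ whose components solve $\nabla\cdot(\sigma\nabla\chi_i)=0$. Let $\chi^R$ solve the same equations in $B_R$, with $\chi^R(x)=x$ on $\p B_R$.

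Alessandrini and Nesi \cite{AN} proved the following extension of the Rad\'o-Kneser-Choquet theorem. If a pair of solutions of such a uniformly elliptic equation maps the boundary of a disc homeomorphically onto a convex curve, preserving orientation, then its Jacobian is positive almost everywhere. Thus $\det\nabla\chi^R>0$ almost everywhere.

Given $\varepsilon>0$, choose an $\R^2$-valued trigonometric polynomial $\phi$ on $\T^3$ with $\|I+D\phi-E\|_{L^2}\leq\varepsilon$. Let $\eta$ be a cutoff with bounded gradient that equals one on $B_{R-1}$ and vanishes on $\p B_R$. The map $\chi^R-\chi$ minimizes the $\sigma$-energy for its boundary values. Comparing it with $x+\eta\phi-\chi$, we get
$$\int_{B_R}|\nabla\chi^R-E|^2dx\leq C\int_{B_R}|I+D\phi-E|^2dx+C_\phi R\, .$$
The negative part of $\det E$ is at most $C(|E|\,|\nabla\chi^R-E|+|\nabla\chi^R-E|^2)$. Moreover, the average of a periodic function over $(x,t)\in B_R\times[0,1]$ is its integral over $\T^3$. Letting $R\to\infty$, we find that $\av{(\det E)_-}\leq C(\varepsilon+\varepsilon^2)$, with $C$ independent of $\varepsilon$. The claim follows.

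{\bf Step 3.} By Step 2 and (\ref{null}), $\det E\,dz$ is a probability measure for which $\det\sigma$ has mean $\det\sigma_*$. H\"older's inequality now gives (\ref{holder}).

{\bf Step 4.} Suppose that equality holds. Then $\det\sigma=\det\sigma_*$ almost everywhere on $\{\det E>0\}$. By the inequality of arithmetic and geometric means,
$$\tfrac12\tr(\sigma_*^{-1}E^T\sigma E)\geq(\det\sigma/\det\sigma_*)^{1/2}\det E=\det E\, .$$
Both sides have integral one by (\ref{null}). Hence $E=0$ almost everywhere on $\{\det E=0\}$, and it remains to show that $\{E=0\}$ is a null set.

The planes on which $\chi_1$ is constant form a set that is invariant under the ergodic action of $\R^2$ by translation along the planes. This set is null, because $\av{E_1}\neq0$. On the other planes $\chi_1$ is a nonconstant solution of a smooth elliptic equation in two variables, so its critical points are isolated.
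\end{proof}

\subsection{Dependence on the rotation vector}
Estimate (\ref{compare}) makes $\omega\mapsto X^\omega$ Lipschitz from $\K_N$ to $L^2$. To control the images of null sets, we need an exponent larger than two.

\begin{lemma}\label{meyers}
For every $N$, the map $\omega\mapsto X^\omega$ is uniformly continuous from $\K_N$ to $C^0(\T^3)$. Moreover, there are $s>2$ and $C$ such that
$$\|X^{\omega'}-X^\omega\|_{L^s}\leq C|\omega'-\omega|\quad\mbox{for all}\ \omega,\omega'\in\K_N\, .$$
\end{lemma}
\begin{proof}
All constants may depend on $N$. On $\K_N$, the fields $X^\omega$ are uniformly bounded and uniformly Lipschitz, and $|df|$ is bounded below. So (\ref{convex}) and (\ref{compare}) give the estimate for $s=2$, and uniform continuity in $C^0$ follows.

It suffices now to treat nearby $\omega$ and $\omega'$. We use the straightening of $\omega$ and write the differential of the defining function of $\omega'$ as
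\begin{equation}\label{lambda}
df'=\lambda\,(\nu-(p,0))\, .
\end{equation}
Because $X^{\omega'}$ is uniformly close to $X^\omega$, the periodic functions $p$ and $\lambda$ satisfy $|p|\leq1$ and $1/C\leq\lambda\leq C$. So the leaf $\{f'=t\}$ is an entire graph $y=\omega\cdot x+\vartheta(x)$, on which $\nabla\vartheta=p$. The function $\vartheta-(\omega'-\omega)\cdot x$ is bounded, uniformly for $t\in[0,1]$.

This leaf minimizes the action, and the flux of $X^\omega$ is unchanged by compactly supported variations. So by Lemma \ref{local}(i), every compactly supported $\phi\in W^{1,2}(\R^2)$ satisfies
$$\int_{{\rm supp}\,\phi}|\nabla\vartheta|^2dx\leq Q\int_{{\rm supp}\,\phi}|\nabla(\vartheta+\phi)|^2dx\, ,$$
with $Q$ depending only on $N$. That is, $\vartheta$ is a quasi-minimum of the Dirichlet integral. The reverse H\"older and Caccioppoli inequalities of Giaquinta and Giusti \cite{GG} provide $s>2$ and $C$, depending only on $Q$, such that for all $R>0$,
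$$\Big(\frac1{|B_R|}\int_{B_R}|\nabla\vartheta|^sdx\Big)^{1/s}\leq\frac CR\,\osc_{B_{4R}}\vartheta\, .$$
We raise this to the power $s$, integrate over $t\in[0,1]$ and let $R\to\infty$. Since $dt=\lambda\,dy$, the result is $\av{\lambda|p|^s}\leq C|\omega'-\omega|^s$. Finally, $|X^{\omega'}-X^\omega|\leq C|p|$ by Lemma \ref{local}(i).
\end{proof}

\subsection{A comparison of Liouville measure and affine area}
We write $\beta''$ for the Hessian of the convex function $\beta$, which exists almost everywhere by Alexandrov's theorem. For $\omega\in\K$, the matrix field $\sigma$ is that of Lemma \ref{local}.

\begin{theorem}\label{main}
There is a measurable function $\mu\geq0$ on $\K$ such that
$$m(\Gamma(A))\leq\int_A\mu\,d\omega\quad\mbox{for}\ A\subset\K\, ,\qquad\mbox{and}\qquad\mu\leq(\det\beta'')^{3/4}\ \mbox{almost everywhere}\, .$$
For almost every $\omega$ at which $\mu=(\det\beta'')^{3/4}$, the function $\det\sigma$ is constant on $\T^3$.
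\end{theorem}

\noindent The measure $(\det\beta'')^{3/4}d\omega$ is the affine area of $\p W$, parametrized by the normal $(-\omega,1)$.

\begin{proof}
It suffices to construct $\mu$ on each $\K_N$, since we can then use it on $\K_N\setminus\K_{N-1}$.

{\bf Step 1.} Extend $\omega\mapsto X^\omega$ by continuity to the closure of $\K_N$, and then to $\R^2$ by Whitney's formula $\sum_i\eta_i(\omega)X^{\omega_i}$. Here the $\eta_i$ form a Whitney partition of unity of the complement, and $\omega_i$ is a point of the closure nearest to the support of $\eta_i$. By Lemma \ref{meyers}, the extension $\hat X$ is continuous into $C^0(\T^3)$ and Lipschitz into $L^s(\T^3)$.

It follows that $\p_\omega\hat X\in L^s_{\rm loc}(\R^2\times\T^3)$. So for almost every $z$, the map $\omega\mapsto\hat X^\omega(z)$ is continuous and in $W^{1,s}_{\rm loc}(\R^2)$. Because $s>2$, such a map sends null sets to sets of zero area and satisfies the area formula \cite{MM}. On $\K_N$ it takes values in $\Sigma_z$. Let $\mathcal J(z,\omega)\geq0$ be its Jacobian there with respect to affine area, and define
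$$\mu(\omega):=\int_{\T^3}\mathcal J(z,\omega)\,dz\, .$$
The area formula and Fubini's theorem give $m(\Gamma(A\cap\K_N))\leq\int_{A\cap\K_N}\mu\,d\omega$.

{\bf Step 2.} Let $\omega\in\K_N\setminus\Q^2$ be a density point of $\K_N$ at which $\beta''$ exists and $\hat X$ is differentiable as a map into $L^2$. Almost every point of $\K_N$ is of this kind. We compute the derivative of $\hat X$ in the straightened coordinates of $\omega$.

For $i=1,2$, choose $\omega_n\in\K_N$ and $t_n\downarrow0$ with $(\omega_n-\omega)/t_n\to e_i$. Let $\lambda_n$ and $p_n$ be defined by (\ref{lambda}) for $\omega'=\omega_n$. Then $p_n\to0$ uniformly and $\|p_n\|_{L^2}\leq Ct_n$. The quotients $(X^{\omega_n}-X^\omega)/t_n$ converge in $L^2$ to the divergence-free field $Z:=\p_{\omega_i}\hat X$. By Lemma \ref{local}(ii), the quotients $p_n/t_n$ converge in $L^2$ to a field $E_i$, and
$$\nu\cdot Z=0\, ,\qquad-(Z_1,Z_2)=\sigma E_i\, .$$
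Since $\dv Z=D\cdot(Z_1,Z_2)+\p_y(\nu\cdot Z)$, we obtain $D\cdot(\sigma E_i)=0$.

Next, $\lambda_np_n$ is minus the $D$-gradient of the defining function of $\omega_n$, and $\lambda_n$ is the $y$-derivative of that function. Therefore
$$D\times(\lambda_np_n)=0\, ,\quad\av{\lambda_np_n}=\omega_n-\omega\, ,\quad D\lambda_n=-\p_y(\lambda_np_n)\, ,\quad\av{\lambda_n}=1\, .$$
The $\lambda_n$ are uniformly Lipschitz, by the definition of $\K_N$. Every limit point is annihilated by $D$ and has mean one, so $\lambda_n\to1$ uniformly. We conclude that $D\times E_i=0$ and $\av{E_i}=e_i$.

{\bf Step 3.} The matrix $E=(E_1,E_2)$ satisfies the hypotheses of Proposition \ref{cell}. Differentiating (\ref{subgradient}) shows that $\sigma_*=\beta''(\omega)$. By (\ref{element}) and the invariance of the Liouville measure,
$$\mu(\omega)=\av{(\det\sigma)^{-1/4}\,|\det(\sigma E)|}=\av{(\det\sigma)^{3/4}\,|\det E|}\, .$$
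Both remaining statements now follow from Proposition \ref{cell}.
\end{proof}

\section{Continuity of the family of foliations}\label{seccont}
In this section the problem is assumed to be integrable. By Proposition \ref{linearize}, all rational and all Diophantine directions then carry KAM foliations. We show that these fill almost all of phase space. The method is a comparison with rational approximations, modelled on the estimates for the Peierls barrier in \cite{Mather} and \cite{MR}.

Let $\mathcal N$ be the unit sphere in case {\bf R} and the open upper hemisphere in case {\bf P}. The constants below are uniform on compact subsets of $\mathcal N$.

\begin{lemma}\label{rational}
Let $k\in\Z^3\setminus\{0\}$ with $k/|k|\in\mathcal N$, and let $\nu\in\mathcal N$ carry a KAM foliation. Then
$$\|X^k-X^\nu\|_{C^0}^3\leq C\,\big|k-|k|\nu\big|\, .$$
\end{lemma}
\begin{proof}
Put $Y:=X^k-X^\nu$, and let $|Y|$ attain its maximum $\varepsilon$ at $z$. Let $f$ define the periodic foliation, with $f-k\cdot z$ periodic. The level sets of $f:\T^3\to\R/\Z$ are homologous closed surfaces, so $Y$ has the same flux through all of them. By the coarea formula, this flux equals $\av{df\cdot Y}$. By (\ref{compare}), applied to the normal vectors $k$ and $|k|\nu$, it is at most $\varepsilon\,|k-|k|\nu|$.

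On the other hand, the flux density is at least $c|Y|^2$ everywhere, by (\ref{convex}). By Proposition \ref{lipschitz}, the level set through $z$ has bounded curvature and contains a piece of area at least $c\,\varepsilon^2$ on which $|Y|\geq\varepsilon/2$. So the flux is at least $c\,\varepsilon^4$.
\end{proof}

\begin{corollary}\label{hoelder}
The map $\nu\mapsto X^\nu\in C^0(\T^3)$ extends to a locally H\"older continuous map on $\mathcal N$, with exponent $1/9$.
\end{corollary}
\begin{proof}
Let $\nu$ and $\nu'$ carry KAM foliations and let $\delta:=|\nu-\nu'|$ be small. By Dirichlet's theorem, for each $T\geq1$ there is a nonzero $k\in\Z^3$ with $|k|\leq CT$ and $|k-|k|\nu|\leq CT^{-1/2}$. Take $T=\delta^{-2/3}$. Then $|k-|k|\nu|$ and $|k-|k|\nu'|$ are both at most $C\delta^{1/3}$. Two applications of Lemma \ref{rational} give $\|X^\nu-X^{\nu'}\|_{C^0}\leq C\delta^{1/9}$.
\end{proof}

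\begin{corollary}\label{full}
For an integrable problem, $m$-almost every point of $\Sigma$ belongs to the calibration of a KAM foliation.
\end{corollary}
\begin{proof}
Fix $z$. The continuous map $\nu\mapsto X^\nu(z)$ from $\mathcal N$ to $\Sigma_z$ is onto. In case {\bf P} this follows from Brouwer's theorem, because $|\psi-\omega|\leq C$. In case {\bf R} it follows from Borsuk's theorem, because $X^{-\nu}=-X^\nu$. The non-Diophantine directions have Hausdorff dimension zero, and by Corollary \ref{hoelder} so does their image.
\end{proof}

\section{Rigidity}\label{secrigid}
It remains to integrate the estimate of Theorem \ref{main} over all directions.

\subsection{Riemannian metrics}
\begin{proof}[Proof of Theorem \ref{th2}]
For a unit vector $\nu$, let $r(\nu)$ be the determinant of the Alexandrov Hessian of $\varphi$ on $\nu^\perp$. On the upper hemisphere, parametrized by $\omega$, we have $r=(1+|\omega|^2)^2\det\beta''$ and the area element is $(1+|\omega|^2)^{-3/2}d\omega$. Hence $r^{3/4}d\nu=(\det\beta'')^{3/4}d\omega$.

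We divide the sphere into six pieces, each contained in a hemisphere $\pm\nu_i>0$. Theorem \ref{main} applies to each of them after relabelling the coordinates. So the KAM foliations occupy a set of measure at most
$$\int_{S^2}r^{3/4}d\nu\leq\Big(\int_{S^2}\varphi\,r\,d\nu\Big)^{3/4}\Big(\int_{S^2}\varphi^{-3}d\nu\Big)^{1/4}\leq3\,|W|^{3/4}|W^\circ|^{1/4}\leq\sqrt{12\pi|W|}\, .$$
This chain is the classical affine isoperimetric inequality \cite{Schneider}. It uses that $r\,d\nu$ is the absolutely continuous part of the surface area measure of $W$, and the Blaschke-Santal\'o inequality $|W|\,|W^\circ|\leq(4\pi/3)^2$ for the polar body $W^\circ$.

If $g$ is integrable, then Corollary \ref{full} yields $4\pi\vol(g)\leq\sqrt{12\pi|W|}$, which is (\ref{volume}). A flat metric is constant in suitable coordinates. Then $W=K_z$ has volume $\frac{4\pi}3\det g$ and equality holds.

Conversely, suppose that equality holds in (\ref{volume}). Then $\mu=(\det\beta'')^{3/4}$ for almost every $\omega\in\R^2$. By Theorem \ref{main} and Lemma \ref{local}(iii), the form $df$ has constant length for almost every $\omega$. Its leaves are minimal, so it is harmonic. The harmonic representative of a class depends linearly on that class, and we have just seen that it has constant length for a dense set of classes in a half-space. So every harmonic $1$-form has constant length. A basis of harmonic forms is then a closed coframe with constant inner products, and $g$ is flat.
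\end{proof}

\begin{proof}[Proof of Corollary \ref{conformal}]
Let $K^0$ be the ellipsoid associated with $g_0$. Then $K_z=a(z)K^0$, so $W\subset\av{a}K^0$ and
$$\sqrt{12\pi|W|}\leq4\pi\av{a}^{3/2}\sqrt{\det g_0}\, ,\qquad\mbox{whereas}\qquad m(\Sigma)=4\pi\av{a^{3/2}}\sqrt{\det g_0}\, .$$
The ratio of the right-hand sides is less than one unless $a$ is constant. Now apply Theorem \ref{th2} and Corollary \ref{full}.
\end{proof}

\begin{remark}\label{example}
There are nonflat integrable metrics. Let $g=e^{2h}dz_1^2+e^{-2h}dz_2^2+dz_3^2$ for a nonconstant periodic function $h(z_3)$. The horizontal tori are minimal. For $(\nu_1,\nu_2)\neq0$, put $b:=(e^{-2h}\nu_1^2+e^{2h}\nu_2^2)^{1/2}$ and
$$df=\nu_1dz_1+\nu_2dz_2+\nu_3\av{b}^{-1}b\,dz_3\, .$$
Then $X$ depends only on $z_3$ and $X_3$ is constant, so $\dv X=0$. No novelty is claimed for this example. To our recollection, counterexamples to Bangert's question for general metrics were announced by H.~Nguyen and by F.~C.~Marques and A.~Neves, along with volume rigidity statements for the flat metric under a symmetry or closeness assumption.
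\end{remark}

\subsection{Potentials}
In case {\bf P} the phase space has infinite measure, and we have to locate the foliations with a large rotation vector accurately.

Adding a function of $x$ to $V$ does not change (\ref{pde}). So we assume from now on that $\int_0^1V(x,u)\,du=0$ for all $x$.

\begin{lemma}\label{infinity}
There is a constant $C_0$ such that, for all sufficiently large $\omega\in\K$, the slope field of the KAM foliation satisfies
$$\big|\,|\psi|^2-|\omega|^2-2V\,\big|\leq C_0/|\omega|\quad\mbox{on}\ \T^3\, .$$
\end{lemma}
\begin{proof}
Write $\omega=e/\varepsilon$ with $|e|=1$. We construct an approximate foliation and compare the true one with it. All estimates are uniform in $e$.

{\bf Step 1.} We solve $D^2v=V_u(x,y+v)-\kappa$ by formal series $v=\sum_{j\geq2}\varepsilon^jv_j(x,y)$ and $\kappa=\sum\varepsilon^j\kappa_j$, with periodic $v_j$ and constant $\kappa_j$. Here $D^2=D\cdot D$. The equation at order $j\geq0$ reads
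$$\p_y^2v_{j+2}+2e\cdot\nabla_x\p_yv_{j+1}+\Delta_xv_j=V_{uu}v_j+G_j-\kappa_j\, ,$$
where $G_0=V_u$ and $G_j$ is determined by the $v_i$ with $i<j$.

Split $v_j=\bar v_j(x)+\tilde v_j$, where $\tilde v_j$ has zero mean in $y$. The mean in $y$ of the equation is a Poisson equation for $\bar v_j$. Its right side does not involve $\bar v_j$, because $V_{uu}$ has zero mean in $y$, and it is solvable for one value of $\kappa_j$. The rest of the equation determines $\tilde v_{j+2}$. So the $v_j$ are found recursively, and $\p_yv_2=V$.

We truncate both series at $j=15$. The equation then holds up to $O(\varepsilon^{14})$. Multiplying it by $1+v_y$ and integrating over $\T^3$ shows that $\kappa=O(\varepsilon^{14})$ as well.

Define $f^*$ by $f^*(x,y+v(x,y))=y-\omega\cdot x$, and let $\psi^*$ and $X^*$ be the associated fields. Then $\dv X^*=O(\varepsilon^{14})$ and $f^*_u\geq\frac12$. Moreover, $\psi^*(x,y+v)=\omega+Dv$. So $\psi^*$ is uniformly Lipschitz and
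$$\psi^*=\omega+\varepsilon Ve+O(\varepsilon^2)\, .$$

{\bf Step 2.} Let $f$ and $X$ belong to the KAM foliation. The function $f^*-f$ is periodic, and its oscillation is uniformly bounded by Proposition \ref{lipschitz}. Therefore
$$\tfrac12\av{(f^*_u+f_u)\,|\psi-\psi^*|^2}=\av{(df^*-df)\cdot(X^*-X)}=-\av{(f^*-f)\dv X^*}=O(\varepsilon^{14})\, .$$
By the same proposition, $\psi-\psi^*$ is uniformly bounded and has Lipschitz constant $O(1/\varepsilon)$. If $\delta$ is its maximal length, the left side is thus at least $c\,\delta^2(\varepsilon\delta)^3$. It follows that $\delta=O(\varepsilon^2)$. Hence $\psi=\omega+\varepsilon Ve+O(\varepsilon^2)$, and squaring proves the lemma.
\end{proof}

\noindent The following is a quantitative form of Theorem \ref{th1}.

\begin{theorem}\label{final}
For every $V\in C^\infty(\T^3)$,
\begin{equation}\label{deficit}
m(\Sigma\setminus\Gamma(\K))\ \geq\ \tfrac14\,|\R^2\setminus\K|+\int_\K\Big(\tfrac14+\tfrac34\det\beta''-\mu\Big)d\omega\, .
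\end{equation}
The integrand is nonnegative, and the right side vanishes only if $V_u\equiv0$.
\end{theorem}
\begin{proof}
The integrand is nonnegative because $\mu\leq(\det\beta'')^{3/4}$ and $t^{3/4}\leq\frac14+\frac34t$ for $t\geq0$.

For large $R$, let $A_R:=\K\cap B_R$ and consider the set of $1$-jets
$$G_R:=\{(z,p)\, |\, |p|^2<R^2+2V(z)-C_0/R\}\, .$$
It has measure $\pi R^2-\pi C_0/R$. By Lemma \ref{infinity}, it is disjoint from the KAM foliations with $|\omega|\geq R$. So Theorem \ref{main} gives
\begin{equation}\label{one}
m(\Sigma\setminus\Gamma(\K))\geq\pi R^2-\int_{A_R}\mu\,d\omega-\pi C_0/R\, .
\end{equation}
By (\ref{subgradient}), we have $\nabla\beta(\omega)=\av{\psi}$ at every $\omega\in\K$ where $\beta$ is differentiable. For large $R$ and $\omega\in A_R$,
$$|\av{\psi}|^2\leq\av{|\psi|^2}\leq R^2+C_0/R\, .$$
This follows from Lemma \ref{infinity} when $\omega$ is large, and from Proposition \ref{lipschitz} otherwise. The measure $\det\beta''\,d\omega$ is the absolutely continuous part of the Monge-Amp\`ere measure of $\beta$, which assigns to a set the area of its gradient image. Hence
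\begin{equation}\label{two}
\int_{A_R}\det\beta''\,d\omega\leq\pi R^2+\pi C_0/R\, .
\end{equation}
In (\ref{one}) we write $\pi R^2=\frac14|B_R|+\frac34\pi R^2$ and bound the last term from below by (\ref{two}). Letting $R\to\infty$ proves (\ref{deficit}).

If the right side of (\ref{deficit}) vanishes, then $\K$ has full measure and $\mu=(\det\beta'')^{3/4}$ almost everywhere. By Theorem \ref{main} and Lemma \ref{local}(iii), there is an $\omega\in\K$ whose hull function has constant derivative $U_y$. Thus $U=y+v(x)$, and the leaves are the graphs of $t+\omega\cdot x+v(x)$. Equation (\ref{pde}) now says that $V_u(x,u)=\Delta v(x)$ for all $u$. Since $V$ is periodic in $u$, this forces $V_u\equiv0$.
\end{proof}

\noindent Theorem \ref{final} contains the second statement of Theorem \ref{th1}. The first follows from it, because for an integrable potential the left side of (\ref{deficit}) is zero by Corollary \ref{full}.

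\end{document}
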